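\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{\bf Critical long-range percolation with the supremum norm:\\ The whole high-dimensional regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider percolation on $\Z^d$ with edge probabilities $1-\exp(-\beta J(\|x-y\|))$, where $J$ is decreasing and decays like $r^{-d-\alpha}$. Mean-field critical behaviour is expected when $d>\min\{6,3\alpha\}$. Hutchcroft proved first-order volume asymptotics and superprocess scaling limits when $d>3\alpha$. In the rest of the range his theorems assume a bound on the two-point function, which was available only for sufficiently spread-out kernels.

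We remove this assumption for the supremum norm: the theorems hold for every admissible $J$ and every $d>\min\{6,3\alpha\}$. The same is true for every norm with the symmetries of the lattice when $d\geq1000$. As a by-product, the usual finite-range spread-out model satisfies the triangle condition for every range $L\geq1$ and every $d\geq7$. All numerical estimates can be checked by hand.
\end{abstract}

\section{Introduction}

\subsection{Mean-field behaviour in long-range percolation}

Large critical clusters of long-range percolation are expected to resemble critical branching random walks throughout the region $d>\min\{6,3\alpha\}$. When $d>3\alpha$, the long edges alone force this behaviour. For this part of the region, Hutchcroft \cite{I} computed the volume tail and the scaling limit with no further assumptions, using a real-space renormalization group method. The boundary $d=3\alpha<6$ is treated in \cite{III}.

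In the remaining part, $d>6$ and $\alpha\geq d/3$, the short edges determine the large-scale geometry. Here the theorems of \cite{I} are conditional on the estimate
\begin{equation}\label{eq:twopoint}
\P_{\beta_c}(x\leftrightarrow y)\preceq\|x-y\|^{2-d}\qquad\text{for all }x\neq y.
\end{equation}
Chen and Sakai \cite{CS} proved \eqref{eq:twopoint} for kernels spread out over a scale $L\geq L_0(d,\alpha)$, building on \cite{HS,HHS03,HHS08}. The threshold $L_0$ is not specified, so this does not cover a given kernel such as $\|x-y\|_\infty^{-d-\alpha}$.

Explicit finite-range models are known to be mean-field on the nearest-neighbour lattice for $d\geq11$ \cite{FH} and on the body-centred cubic lattice for $d\geq9$ \cite{HKS}. Handa, Kamijima and Sakai \cite{HKS} pose the problem of finding a natural lattice, with no large parameter, on which one can reach $d=7$. Blanc-Renaudie \cite{BR} has recently shown that for finite-range models mean-field behaviour can be certified by a finite computation whenever it holds, but with constants too large to use.

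In this paper we prove \eqref{eq:twopoint} for all $d>6$ and $\alpha\geq d/3$, with no spread-out parameter, for every admissible kernel built from the supremum norm.

\medskip\noindent\textbf{Asymptotic notation.} We write $\preceq$ for an inequality up to a constant depending only on the dimension and the kernel. The Euclidean norm is $|x|$, and $\langle x\rangle=\max\{1,|x|\}$. We write $\delta$ for the indicator of the origin and $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$. Integrals without a stated domain are over $[-\pi,\pi]^d$ with normalized Lebesgue measure. The notation $\|\cdot\|_p$ denotes the $\ell^p$ norm on $\Z^d$ or the $L^p$ norm on the torus.

\subsection{Definition of the models}

We use the setting of \cite{I}. Let $\|\cdot\|$ be a norm whose unit ball has volume one, and let $\alpha>0$. A kernel is \textbf{admissible} if it is a decreasing, differentiable function $J$ of the distance, vanishing at infinity, with
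\[
|J'(r)|=(1+\delta_r)r^{-d-\alpha-1},\qquad\delta_r\to0,\qquad\int^\infty|\delta_r|\,\frac{dr}{r}<\infty.
\]
Under $\P_\beta$ each edge $\{x,y\}$ is open independently with probability $1-\exp(-\beta J(\|x-y\|))$. We write $\beta_c$ for the critical point, $K$ for the cluster of the origin, and $\E_{\beta,r}$ for expectation in the model with kernel $(J-J(r))_+$. Let $\Gamma$ be the group of signed permutations of the coordinates. We call a norm or a function \textbf{symmetric} if it is $\Gamma$-invariant. All $\ell^p$ norms are symmetric.

The proofs use a second parametrization. A \textbf{step distribution} is a symmetric probability distribution $D$ on $\Z^d$ with $D(0)=0$ and $D(e_1)>0$. For $0\leq z\leq1/\|D\|_\infty$, open each edge $\{x,y\}$ independently with probability $zD(y-x)$. Let $\tau_z(x)$ be the probability that $0\leftrightarrow x$, and put
\[
\chi(z)=\|\tau_z\|_1,\qquad z_c=\sup\{z:\chi(z)<\infty\},\qquad\lambda(k)=1-\hat D(k).
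\]
Counting paths gives $z_c\geq1$. Since $D(e_1)>0$, we have $|k|^2\preceq\lambda(k)$.

\subsection{Statement of results}

There is an absolute constant $c_0>0$ for which the following two theorems hold.

\begin{theorem}[Cluster volumes and superprocess limits]\label{thm:main}
Let $d>\min\{6,3\alpha\}$ and let $J$ be any admissible kernel. Suppose that one of the following holds:
\begin{enumerate}
\item The norm is a multiple of the supremum norm.
\item The norm is symmetric and $d\geq1000$.
\item The norm is symmetric and every edge is open with probability at most $c_0$ at $\beta_c$.
\end{enumerate}
Then there is a constant $A>0$ such that, for each integer $p\geq1$,
\[
\E_{\beta_c,r}|K|^p\sim(2p-3)!!\,A^{p-1}\frac{\alpha}{\beta_c}r^{(2p-1)\alpha}
\qquad\text{and}\qquad
\P_{\beta_c}(|K|\geq n)\sim\frac{\alpha}{\beta_c}\sqrt{\frac{2}{\pi An}}
\]
as $r,n\to\infty$. Moreover, there are functions $\zeta$ and $\eta$ such that, for each $t>0$,
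\[
\frac1{\eta(R)}\P_{\beta_c}\Bigl(|K|\geq t\zeta(R),\ \frac1{\zeta(R)}\sum_{x\in K}\delta_{x/R}\in\cdot\Bigr)\to\mathbb N\bigl(\mu(\R^d)\geq t,\ \mu\in\cdot\bigr)
\]
weakly as $R\to\infty$. Here $\mathbb N$ is the canonical measure of the integrated $\alpha$-stable superprocess if $\alpha<2$, and of integrated super-Brownian motion if $\alpha\geq2$, normalized as in \cite{I}. The function $\zeta(R)$ is asymptotic to a multiple of $R^{2\alpha}$, $R^4(\log R)^{-2}$ or $R^4$ according as $\alpha<2$, $\alpha=2$ or $\alpha>2$, and $\eta(R)\sim\mathrm{const.}\,\zeta(R)^{-1/2}$.
\end{theorem}

Theorems I.1.6 and I.1.9 of \cite{I} state that these conclusions hold if $d>3\alpha$, and also if $d>6$ and \eqref{eq:twopoint} holds. Our contribution is therefore the following theorem, which supplies \eqref{eq:twopoint}.

\begin{theorem}[Infrared and pointwise bounds]\label{thm:D}
Let $d\geq7$ and let $D$ be a step distribution. Suppose that one of the following holds:
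\begin{enumerate}
\item On $\Z^d\setminus\{0\}$, $D$ is a non-increasing function of $\|x\|_\infty$.
\item $d\geq1000$.
\item $\|D\|_\infty\leq c_0$.
\end{enumerate}
Then $|\hat\tau_z(k)|\preceq(z_c-z+\lambda(k))^{-1}$ for all $z<z_c$, and $\tau_{z_c}*\tau_{z_c}*\tau_{z_c}(0)\leq1.018$. If in addition $D(x)\preceq\langle x\rangle^{-d-7/3}$, then
\[
\tau_{z_c}(x)\preceq\langle x\rangle^{2-d}\qquad\text{for every }x\in\Z^d.
\]
\end{theorem}

Taking $D$ uniform on a punctured cube gives the following.

\begin{corollary}\label{cor:finite}
Let $d\geq7$ and $L\geq1$, and join $x,y\in\Z^d$ when $0<\|x-y\|_\infty\leq L$. Critical bond percolation on this graph satisfies the triangle condition and the bound \eqref{eq:twopoint}.
\end{corollary}

In particular the exponents $\gamma$, $\beta$ and $\delta$ of this graph take their mean-field values \cite{AN,BA}. As far as we know, the case $L=1$, $d=7$ is the first explicit seven-dimensional finite-range lattice for which this has been proved.

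\begin{remark}[What remains open]
Case 1 of Theorem~\ref{thm:main} covers the entire conjectured high-dimensional regime for the supremum norm. We do not settle the problem for every norm. When $\alpha\geq d/3$, we do not treat non-symmetric norms, and for other symmetric norms with $7\leq d<1000$ we need the condition in Case 3. For the Euclidean norm the admissible kernels come arbitrarily close to the nearest-neighbour model, which our estimates do not reach in low dimensions.
\end{remark}

\subsection{Relation to other approaches}

The infrared bound is proved with the lace expansion and the bootstrap method of Hara and Slade \cite{HS}. We follow the Fourier-space organization of \cite{BCHSS,HHS08}, including their diagrams $T$, $W$ and $H$. The argument is thus perturbative, but the small parameter is supplied by the lattice: the smallest cube in $\Z^7$ already has $2186$ non-zero points.

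The work lies in making the constants small enough, uniformly in $J$. We symmetrize the cosine weight, distribute it over a diagram by Minkowski's inequality, and estimate weighted lines by a resolvent identity. Uniformity in the kernel comes from convexity.

The pointwise bound is usually obtained from $x$-space estimates on the expansion coefficients \cite{HHS03,Hara,CS}. We instead deduce it from the infrared bound, using a sprinkling inequality from \cite{Hyp}. The idea of propagating pointwise bounds with this inequality is due to Duminil-Copin, Markar, Panis and Slade \cite{DMPS}; see also \cite{DP,BR}. The method of \cite{DMPS} gives the decay $|x|^{2-d+\eps}$, and the Fourier input lets us remove the $\eps$.

\section{Background}

Fix a step distribution $D$. We drop the subscript $z$ when it is clear from context, and put
\[
g=zD*\tau,\qquad G=\delta+g.
\]
The BK inequality gives $\tau\leq G$.

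\subsection{Sprinkling and differential inequalities}

\begin{lemma}[Sprinkling]\label{lem:sprinkle}
If $z\leq z'<z_c$ then $\tau_{z'}\leq\tau_z+(z'-z)\,\tau_z*D*\tau_{z'}$.
\end{lemma}

\begin{proof}
Use the monotone coupling, and let $C$ be the $z$-cluster of $0$. Suppose that $x\notin C$ is $z'$-connected to $0$, and consider the last edge $(u,v)$ leaving $C$ on a $z'$-open path to $x$. This edge is $z'$-open and $z$-closed, $u$ is $z$-connected to $0$ without it, and $v$ is $z'$-connected to $x$ off $C$. The first two events are independent, with probabilities $(z'-z)D(v-u)$ and at most $\tau_z(u)$. Given $C$ and the edges touching it, the third has probability at most $\tau_{z'}(x-v)$. Sum over $u$ and $v$.
\end{proof}

Let $\nu=d+7/3$ and define
\[
[f]=\sup_{k\neq0}\frac1{\lambda(k)}\sum_x(1-\cos k\cdot x)|f(x)|,\qquad|f|_*=\sup_x\langle x\rangle^\nu|f(x)|.
\]
Note that $[D]=1$. For even, non-negative $f_1,\ldots,f_n$ we have
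\begin{equation}\label{eq:conv}
[f_1*\cdots*f_n]\leq\sum_i[f_i]\prod_{j\neq i}\|f_j\|_1,\qquad
|f_1*\cdots*f_n|_*\leq n^\nu\sum_i|f_i|_*\prod_{j\neq i}\|f_j\|_1.
\end{equation}
The first bound follows by telescoping $\prod\hat f_i(0)-\prod\hat f_i(k)$. The second holds because one of $n$ vectors with sum $x$ has length at least $|x|/n$.

\begin{lemma}\label{lem:cont}
The maps $z\mapsto\tau_z$ and $z\mapsto g_z$ are continuous on $[0,z_c)$ in the norm $\|\cdot\|_1+[\,\cdot\,]$. For $z<z_c$ we have $\tau_z\leq\delta+\int_0^z\tau_s*D*\tau_s\,ds$, and $|\tau_z|_*<\infty$ if $|D|_*<\infty$.
\end{lemma}

\begin{proof}
Let $z\leq z'\leq z_1<z_c$ with $(z'-z)\chi(z_1)\leq1/2$. Iterating Lemma~\ref{lem:sprinkle} gives
\[
0\leq\tau_{z'}-\tau_z\leq\sum_{n\geq1}(z'-z)^n\,\tau_z*(D*\tau_z)^{*n}.
\]
By \eqref{eq:conv}, finiteness of either norm passes from $z$ to $z'$, and the norm of the difference is $O(z'-z)$. Finitely many such steps lead from $0$ to $z_1$. The integral inequality follows by summing Lemma~\ref{lem:sprinkle} over a fine partition of $[0,z]$.
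\end{proof}

We also use the inequality of Aizenman and Newman \cite{AN}: for $z<z_c$, the lower right derivative of $\chi$ satisfies
\begin{equation}\label{eq:AN}
\chi'(z)\geq\chi(z)^2\bigl(1-D*\tau*\tau*\tau(0)\bigr).
\end{equation}
This is Russo's formula combined with the bound $\E[|K_0||K_v|\mathbf 1(0\nleftrightarrow v)]\geq\chi^2(1-\tau*\tau*\tau(v))$, where $K_v$ is the cluster of $v$. See \cite[Section I.4.1]{I} for a proof of this bound with infinite-range kernels.

\subsection{The lace expansion}

Define the following kernels on pairs of vertices:
\begin{align*}
\Delta_x(u,u')&=\tau(u-x)\tau(u'-x)\tau(u'-u),\\
L(u,u';v,v')&=\tau(v-u)\,g(v'-u'),\\
Q_1(v,v';u,u')&=\tau(v'-v)\tau(u'-v)\tau(u-v')\tau(u'-u),\\
Q_2(v,v';u,u')&=\mathbf 1(u=v')\,\tau(u'-v)\sum_a\tau(a-v)\tau(a-v')\tau(u'-a).
\end{align*}
Let $Q=Q_1+Q_2$. We multiply these kernels as matrices indexed by $(\Z^d)^2$.

\begin{theorem}[Hara--Slade]\label{thm:lace}
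For $z<z_c$ there are symmetric functions $\Pi^{(N)}\geq0$, $N\geq0$, such that the functions $F_M=\delta+\sum_{N=0}^M(-1)^N\Pi^{(N)}$ satisfy
\[
|\tau-F_M-F_M*g|\leq\Pi^{(M)}*g\qquad\text{for every }M\geq1.
\]
Moreover, $\Pi^{(0)}(x)\leq\tau(x)^2\mathbf 1(x\neq0)$, and $\Pi^{(N)}(x)\leq\Delta_0(LQ)^{N-1}L\Delta_x$ for $N\geq1$.
\end{theorem}

See \cite[Section 2]{HS}. The form above is that of \cite[Sections 3 and 4.1]{BCHSS} and \cite[Chapter 10]{Slade}, where $\Delta$, $L$ and $Q$ are called $A_3$, $B_1$ and $B_2$. The derivation uses only independence of the edges and the BK inequality, and it is applied to infinite-range $D$ in \cite{HHS08,CS}.

\section{The random walk condition}

For $p=2,3$ define
\[
\Phi_p(s)=\Bigl(\frac{|s|}{1-s_+}\Bigr)^p,\qquad I_p=\int\Phi_p(\hat D).
\]
Each $\Phi_p$ is convex on $(-\infty,1)$, being a power of a non-negative convex function. After this section, the three hypotheses of Theorem~\ref{thm:D} are used only through the following proposition.

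\begin{prop}\label{prop:RW}
Under any of the hypotheses of Theorem~\ref{thm:D},
\begin{equation}\tag{RW}\label{RW}
\|D\|_\infty\leq0.0005,\qquad I_2\leq0.0015,\qquad I_3\leq0.0031.
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:RW}, Case 1]
Here $D$ is a mixture of the uniform distributions on the punctured cubes $\{0<\|x\|_\infty\leq L\}$ with $L\geq1$. By convexity we may assume that $D$ is one of them. Put $\ell=2L+1$ and $\Omega=\ell^d\geq2187$. Then $\int\hat D^2=\|D\|_\infty\leq1/2186$, and
\[
\hat D=\frac{\Omega f-1}{\Omega-1}\leq f,\qquad\text{where}\qquad f(k)=\prod_{j=1}^d\varphi\Bigl(\frac{k_j}{2\pi}\Bigr),\quad\varphi(t)=\frac{\sin\pi\ell t}{\ell\sin\pi t}.
\]
We claim that for $n\geq3$,
\begin{equation}\label{eq:dirichlet}
\int_{-1/2}^{1/2}|\varphi(t)|^n\,dt\leq\sqrt{\frac{3}{4\pi n}}+3^{-n-1}.
\end{equation}
On the central lobe we argue as in \cite{Ball}. The Taylor series of $\log(\sin x/x)$ has only negative coefficients and begins with $-x^2/6$. Hence $0\leq\varphi(t)\leq\exp(-\pi^2(\ell^2-1)t^2/6)$ for $|t|\leq1/\ell$, and this interval contributes at most $(6/\pi n(\ell^2-1))^{1/2}$.

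If $\ell=3$, the rest of the interval has measure $1/3$ and $|\varphi|\leq1/3$ there, which gives \eqref{eq:dirichlet}. If $\ell\geq5$, the bound $|\varphi(t)|\leq1/(2\ell|t|)$ shows that the rest contributes at most $2^{1-n}/(5(n-1))\leq0.2/\sqrt n$. The central lobe contributes at most $0.283/\sqrt n$, so \eqref{eq:dirichlet} holds again.

Let $a_n=\int|f|^n$. Since $d\geq7$, $a_n$ is at most the seventh power of the right side of \eqref{eq:dirichlet}. Thus
\[
a_3\leq1.92\cdot10^{-4},\quad a_4\leq5.9\cdot10^{-5},\quad a_5\leq2.5\cdot10^{-5},\quad a_n\leq0.0068\,n^{-7/2}\quad(n\geq6).
\]
We also have $\int|\hat D|^3\leq\bigl((2187a_3^{1/3}+1)/2186\bigr)^3\leq0.0002$. Comparison with integrals gives
\[
0.045\leq\sum_{n\geq6}n^{-5/2}\leq\tfrac23(5.5)^{-3/2}\leq0.052,\qquad\sum_{n\geq6}n^{-3/2}\leq2(5.5)^{-1/2}\leq0.853.
\]
Since $(n-1)(n-2)\leq n^2-8n/3$ for $n\geq6$, it follows that $\sum_{n\geq6}(n-1)(n-2)n^{-7/2}\leq0.74$. Finally,
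\[
\Phi_2(s)=s^2+\sum_{n\geq3}(n-1)s_+^n,\qquad\Phi_3(s)=|s|^3+\sum_{n\geq4}\binom{n-1}2s_+^n,
\]
and $\hat D_+\leq|f|$, so that
\begin{align*}
I_2&\leq\tfrac1{2186}+2a_3+3a_4+4a_5+0.0068\cdot0.052\leq0.00148,\\
I_3&\leq0.0002+3a_4+6a_5+0.0034\cdot0.74\leq0.00305.\qedhere
\end{align*}
\end{proof}

For the other two cases we show that the nearest-neighbour walk is extremal. Let $Y_n=\frac1n\sum_{i=1}^n\cos\theta_i$, where the $\theta_i$ are independent and uniform on $[-\pi,\pi]$.

\begin{lemma}\label{lem:frame}
If $n\leq d$ and $\Phi\geq0$ is convex on $[-1,1)$, then $\int\Phi(\hat D)\leq\E\Phi(Y_n)$. Moreover, every non-zero $\Gamma$-orbit has at least $2d$ elements.
\end{lemma}

\begin{proof}
Every non-zero orbit $O$ spans $\R^d$ and satisfies $O=-O$, which gives the second claim. Choose linearly independent $y_1,\ldots,y_n\in O$, and let $U$ be uniform on $\{\pm y_i\}$. The average of the images of $U$ under $\Gamma$ is uniform on $O$. Hence $D$ is a mixture of distributions of the same form as $U$. The map $k\mapsto(k\cdot y_i)_{i\leq n}$ is a surjective homomorphism of tori, so $\hat U$ has the law of $Y_n$. Now apply Jensen's inequality.
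\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:RW}, Cases 2 and 3]
Let $d\geq1000$ and $Y=Y_d$. Then $\|D\|_\infty\leq1/(2d)=\E Y^2\leq0.0005$. On $\{Y\leq1/4\}$ we have $\Phi_p(Y)\leq(4/3)^pY^2$. This event therefore contributes at most $0.0009$ to $\E\Phi_2(Y)$ and at most $0.0012$ to $\E\Phi_3(Y)$.

Hoeffding's inequality gives $\P(Y>1/4)\leq e^{-d/32}\leq e^{-31}$. The bound $1-\cos\theta\geq2(\theta/\pi)^2$ and the AM--GM inequality give $\E(1-Y)^{-6}\leq2^{-6}(1-12/d)^{-d}\leq e^9$. By Cauchy--Schwarz, $\{Y>1/4\}$ contributes at most $e^{-11}$ to each expectation. Case 2 follows from Lemma~\ref{lem:frame}.

For Case 3 let $\Phi=\Phi_2+\Phi_3$. Since $7>6$ we have $\E\Phi(Y_7)<\infty$, so we can fix $t\in(0,1)$ with $\E(\Phi(Y_7)-\Phi(t))_+\leq0.001$. For all $s\in[-1,1)$,
\[
\Phi(s)\leq2s^2(1-t)^{-3}+(\Phi(s)-\Phi(t))_+,
\]
and the last term is convex. Lemma~\ref{lem:frame} gives $I_2+I_3\leq2(1-t)^{-3}\|D\|_\infty+0.001$. It suffices to take $c_0=(1-t)^3/4000$.
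\end{proof}

\section{The infrared bound}

The goal of this section is the following proposition.

\begin{prop}\label{prop:IR}
Let $d\geq7$ and suppose that \eqref{RW} holds. Then $z_c\leq1.021$. For $z=z_c-\eps\in[0,z_c)$ we have $\tau*\tau*\tau(0)\leq1.018$ and
\begin{equation}\label{eq:IR}
\chi(z)\leq\frac1{0.988\,\eps},\qquad|\hat\tau_z(k)|\preceq\frac1{\eps+\lambda(k)},\qquad[\tau_z]\preceq\eps^{-2}.
\end{equation}
\end{prop}

For $k\neq0$ define the \textbf{symmetrized weight}
\[
w(x)=w_k(x)=\frac1{|\Gamma|}\sum_{\sigma\in\Gamma}\bigl(1-\cos(\sigma k\cdot x)\bigr).
\]
This function is symmetric and vanishes at $0$. If $f$ is symmetric then $\sum wf=\sum(1-\cos k\cdot x)f$. Also $\sqrt w$ is subadditive, since $\sqrt{2w(x)}$ is the $L^2(\Gamma)$ norm of $\sigma\mapsto1-e^{i\sigma k\cdot x}$.

Let $h=G*g$. We bootstrap on the five quantities
\begin{gather*}
T=\|G*G*g\|_\infty,\qquad S=\|G*G*G-\delta\|_\infty,\qquad
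W=\sup_{k\neq0}\frac{\|(wg)*G\|_\infty}{\lambda(k)},\qquad W_0=\sup_{k\neq0}\frac{\sum wg^2}{\lambda(k)},\\
H=\sup_{k\neq0,\,y,y'}\frac1{\lambda(k)}\sum_{x_1,x_2,x_3}G(x_1)G(x_2)G(x_3)\,h(x_2-x_1+y)\,h(x_3-x_2+y')\,(wg)(x_1-x_3).
\end{gather*}
We also write
\[
T'=1+S,\qquad q=2TT',\qquad\gamma_\infty=\|g\|_\infty,\qquad\gamma_2=\|g\|_2^2,\qquad\gamma_3=\|\hat g\|_3^3.
\]
Expanding $G=\delta+g$ gives
\begin{equation}\label{eq:TS}
T\leq\gamma_\infty+2\gamma_2+\gamma_3,\qquad S\leq3\gamma_\infty+3\gamma_2+\gamma_3.
\end{equation}

The proof of Proposition~\ref{prop:IR} rests on two lemmas. The first bounds the expansion coefficients by the five quantities, and the second goes in the opposite direction.

\begin{lemma}[Diagrammatic estimates]\label{lem:diag}
Let $\rho_N=[\Pi^{(N)}]$. Then $\|\Pi^{(0)}\|_1\leq T/2$, $\rho_0\leq W_0$, and $\|\Pi^{(N)}\|_1\leq TT'^2q^{N-1}$ for $N\geq1$. Moreover,
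\begin{align*}
\sqrt{\rho_1}&\leq\sqrt{W_0+(T'^2-1)W}+2\sqrt{WTT'},\\
\sqrt{\rho_N}&\leq q^{(N-2)/2}\Bigl(NT'\sqrt{Wq}+2\sqrt{WTT'q}+(N-1)T'\sqrt{WT^2+H}\Bigr)\qquad(N\geq2).
\end{align*}
\end{lemma}

\begin{lemma}[Weighted estimates]\label{lem:weight}
Let $d\geq7$ and suppose that $G=\delta+b*G$ for a real, symmetric $b\in\ell^1$. Put $E(k)=\sum_x(1-\cos k\cdot x)|b(x)|$, and suppose that $E\leq\kappa(1-\hat b)$ for some $\kappa>0$. Define
\[
\xi=\Bigl(\sqrt{2\gamma_\infty}+\sqrt{4\kappa(\gamma_2+\gamma_3)}\Bigr)^2,\qquad V=14^{-1/2}+2\gamma_2^{1/2}+\gamma_3^{2/3}+(4\kappa\xi)^{1/2}T'^{1/6}.
\]
Then
\[
W_0\leq\tfrac12\xi\,[b],\qquad W\leq\bigl(\tfrac1{14}+S+\xi\bigr)[b],\qquad H\leq T'\bigl(\gamma_2^{1/2}+\gamma_3^{2/3}\bigr)^2V\,[b].
\]
\end{lemma}

\subsection{The bootstrap}

\begin{proof}[Proof of Proposition~\ref{prop:IR} given Lemmas~\ref{lem:diag} and~\ref{lem:weight}]
The five quantities vanish at $z=0$. Each is a supremum of multilinear expressions controlled by $\|g\|_1$ and $[g]$, so each is continuous on $[0,z_c)$ by Lemma~\ref{lem:cont}. We show that if $0<z<z_c$ and
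\begin{equation}\label{eq:boot}
T\leq0.012,\quad S\leq0.018,\quad W\leq0.22,\quad W_0\leq0.05,\quad H\leq0.009,
\end{equation}
then all five inequalities are strict. It follows that \eqref{eq:boot} holds for every $z<z_c$.

\medskip\noindent\textbf{Step 1: The expansion coefficients.}
Assume \eqref{eq:boot}, so that $T'\leq1.018$ and $q\leq0.025$. Lemma~\ref{lem:diag} gives
\[
\sum_{N\geq0}\|\Pi^{(N)}\|_1\leq0.006+\frac{0.012\cdot1.018^2}{0.975}\leq0.02.
\]
It also gives $\rho_0\leq0.05$, $\rho_1\leq(0.2409+0.1037)^2\leq0.119$, and
\[
\rho_N\leq0.025^{N-2}\bigl(0.076N+0.017+0.097(N-1)\bigr)^2\qquad(N\geq2).
\]
Hence $\rho_2\leq0.071$ and $\sum_{N\geq3}\rho_N\leq0.006$, so that
\[
\sum_N\rho_N\leq0.25,\qquad\sum_{N\text{ odd}}\rho_N\leq0.125.
\]
The remainder in Theorem~\ref{thm:lace} therefore tends to zero in $\ell^1$. Thus $\tau=F*G$, where $F=\delta+\sum_N(-1)^N\Pi^{(N)}$ satisfies
\[
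\|F-\delta\|_1\leq0.02,\qquad[F]\leq0.25,\qquad\hat F(0)-\hat F(k)\geq-0.125\,\lambda(k).
\]
Convolving with $zD$ gives $G=\delta+b*G$, where $b=zD*F$.

\medskip\noindent\textbf{Step 2: The denominator.}
Let $\psi=1-\hat b$, so that $\hat G\psi=1$. Since $\hat G(0)>0$, the number $s=z\hat F(0)$ is less than $1$. In particular $0.98z<1$ and $z\leq1.021$. By \eqref{eq:conv},
\[
E\leq z(1.02+0.25)\lambda=1.27z\lambda,\qquad\text{so that}\qquad[b]\leq1.3.
\]
If $\hat D(k)\geq0$, then $\lambda\leq1$ and
\[
\psi=1-s+s\lambda+z\hat D\,(\hat F(0)-\hat F)\geq1-s+s\lambda-0.125z\lambda.
\]
This is at least $(1-0.125z)\lambda$, and it is also at least $0.855z\lambda$. If $\hat D(k)<0$, then $\psi\geq1+0.98z|\hat D|\geq\max\{1,0.98z\lambda\}$. In both cases
\begin{equation}\label{eq:psi}
\psi\geq0.872(1-\hat D_+)\qquad\text{and}\qquad\psi\geq0.855z\lambda.
\end{equation}
As $1.27/0.855\leq1.5$, Lemma~\ref{lem:weight} applies with $\kappa=1.5$. Moreover,
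\[
|\hat g|=\frac{|\hat b|}{\psi}\leq\frac{1.021\cdot1.02}{0.872}\cdot\frac{|\hat D|}{1-\hat D_+}\leq1.2\,\frac{|\hat D|}{1-\hat D_+}.
\]

\medskip\noindent\textbf{Step 3: Improving the bounds.}
By \eqref{RW} we have $\gamma_2\leq1.2^2I_2\leq0.0022$ and $\gamma_3\leq1.2^3I_3\leq0.0054$. Since $g\leq zD+zD*g$ and $\|D\|_2^2\leq\|D\|_\infty$,
\[
\gamma_\infty\leq1.021\bigl(0.0005+\sqrt{0.0005\cdot0.0022}\bigr)\leq0.0016.
\]
Thus \eqref{eq:TS} gives $T\leq0.0114$ and $S\leq0.0168$. In Lemma~\ref{lem:weight} we have
\begin{gather*}
\xi\leq(0.05657+0.21355)^2\leq0.073,\qquad\gamma_2^{1/2}+\gamma_3^{2/3}\leq0.047+0.031=0.078,\\
V\leq0.268+0.094+0.031+0.664\leq1.06.
\end{gather*}
Consequently
\begin{gather*}
W_0\leq0.0365\cdot1.3\leq0.0475,\qquad W\leq(0.0715+0.0168+0.073)\cdot1.3\leq0.21,\\
H\leq1.018\cdot0.078^2\cdot1.06\cdot1.3\leq0.0086.
\end{gather*}
All five inequalities in \eqref{eq:boot} are strict, as required.

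\medskip\noindent\textbf{Step 4: Conclusion.}
We now know that Steps 1 and 2 apply at every $0<z<z_c$. This gives $z_c\leq1.021$ and $\tau*\tau*\tau(0)\leq T'\leq1.018$. The quantity $D*\tau*\tau*\tau(0)$ is increasing in $z$ and is at most $T/z$. Letting $z\uparrow z_c\geq1$ shows that it never exceeds $0.012$. By \eqref{eq:AN}, $1/\chi$ decreases at rate at least $0.988$, which proves the first bound in \eqref{eq:IR}.

Next, $\hat G\leq\hat G(0)=1+z\chi\preceq1/\eps$, while $\hat G\preceq1/\lambda$ by \eqref{eq:psi}. Since $\hat\tau=\hat F\hat G$, the second bound follows. For the third,
\[
\sum_x(1-\cos k\cdot x)\tau(x)\leq\hat G(0)-\hat G(k)=(\hat b(0)-\hat b(k))\hat G(0)\hat G(k)\leq1.3\,\lambda(k)\hat G(0)^2.\qedhere
\]
\end{proof}

\subsection{Diagrammatic estimates}

\begin{proof}[Proof of Lemma~\ref{lem:diag}]
For $N=0$, use $\Pi^{(0)}\leq g^2$ and $2g*g\leq G*G*g$. From now on let $N\geq1$.

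\medskip\noindent\textbf{Row and column sums.}
Let $\phi=\tau\cdot(\tau*\tau)$, so that $\|\phi\|_1=\|\Delta_0\|_1=\tau*\tau*\tau(0)\leq T'$. Let $R$ be the diagonal kernel with entries $\tau(u'-u)$. The row sums of $LR$ and the column sums of $RL$ are values of $\tau*\tau*g$, and so are at most $T$.

The row or column sum of $Q_1$ at a pair with difference $y$ is $\tau(y)\,(\tau*\tau*\tau)(y)\leq T'\tau(y)$. The corresponding sum for $Q_2$ is $(\phi*\tau)(y)$. Hence the row sums of $LQ$ and the column sums of $QL$ are at most $2TT'=q$. It follows that for $j\geq0$,
\begin{equation}\label{eq:ends}
\begin{aligned}
\|\Delta_0(LQ)^j\|_1,\ \|(QL)^j\Delta_0\|_1&\leq T'q^j,\\
\|\Delta_0(LQ)^jLR\|_1,\ \|RL(QL)^j\Delta_0\|_1&\leq TT'q^j.
\end{aligned}
\end{equation}
Since $\sum_x\Delta_x(v,v')=\phi(v'-v)$, the entries of $L\sum_x\Delta_x$ are values of $\phi*\tau*g$, and so are at most $TT'$. This proves the bound on $\|\Pi^{(N)}\|_1$.

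\medskip\noindent\textbf{Distributing the weight.}
Expand $\Delta_0(LQ)^{N-1}L\Delta_x$ as a sum over its internal vertices. Follow one side of the diagram from $0$ to $x$, starting with the step $0\to u'$ in $\Delta_0$. In each $L$ take the step $u\to v$ or $u'\to v'$, in each $Q$ take the step $v\to u'$ or $v'\to u$, and finish with a step to $x$ in $\Delta_x$. This writes $x=\sum_{j=1}^{2N+1}x_j$. Each $x_j$ is the displacement along a single line, except that the step $v'\to u$ is zero in $Q_2$.

Let $\mathcal E_j$ be the sum of the diagram over all its vertices, including $x$, with the extra factor $w(x_j)/\lambda(k)$. Subadditivity of $\sqrt w$ and Minkowski's inequality give
\begin{equation}\label{eq:mink}
\Bigl(\lambda(k)^{-1}\sum w\Pi^{(N)}\Bigr)^{1/2}\leq\sum_{j=1}^{2N+1}\sqrt{\mathcal E_j}.
\end{equation}

To bound $\mathcal E_j$, write the diagram as $PMP'_x$. Here the middle kernel $M$ carries the weight, and $P'_x$ is the translate of $P'_0$ by $x$. Then
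\[
\sum_xPMP'_x\leq\|P\|_1\,\|M\|_\diamond\,\|P'_0\|_1,\qquad\text{where}\qquad\|M\|_\diamond=\sup_{u,u',v,v'}\sum_xM(u,u';v+x,v'+x).
\]
If $M$ consists of two parallel lines, one of them weighted, then $\|M\|_\diamond\leq W$, because $w\tau\leq wg$ and $\tau,g\leq G$. There are three cases, and in each we bound $P$ and $P'_0$ using \eqref{eq:ends}.

\begin{enumerate}
\item \emph{The weight lies in one of the $N$ copies of $L$.} Taking $M$ to be this copy gives $\mathcal E_j\leq WT'^2q^{N-1}$.
\item \emph{The weight lies in $\Delta_0$ or $\Delta_x$.} Take $M$ to be the two lines meeting at $0$ or at $x$, and attach the third line to the neighbouring $L$ as a factor $R$. This gives $\mathcal E_j\leq WTT'q^{N-1}$.
\item \emph{The weight lies in one of the $N-1$ copies of $Q$.} For $Q_1$, take $M$ to be the lines $v\to u'$ and $v'\to u$, and attach the other two lines to the neighbouring copies of $L$. This gives $WT^2T'^2q^{N-2}$. For $Q_2$, only the step $v\to u'$ contributes, and we take $M=LQ_2L$ with this line weighted. Translate the vertex $a$ to the origin. Summing over translations of the outer pairs turns each $L$ into a line $\tau*g\leq h$, so that $\|M\|_\diamond\leq H$. In total, $\mathcal E_j\leq(WT^2+H)T'^2q^{N-2}$.
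\end{enumerate}
Substituting into \eqref{eq:mink} proves the claim for $N\geq2$.

For $N=1$ we refine the first case. The term in which both triangles are collapsed to a point contributes $\lambda(k)^{-1}\sum wg\tau\leq W_0$. The other configurations of the two triangles have total mass at most $T'^2-1$, and each contributes at most $W$ times its mass.
\end{proof}

\subsection{Weighted estimates}

\begin{proof}[Proof of Lemma~\ref{lem:weight}]
Fix $k\neq0$ and write $E=E(k)$. We have $\hat G(1-\hat b)=1$ and $1-\hat b\geq0$. Hence $\hat G>0$ and $\|\hat G\|_3^3=G*G*G(0)\leq T'$. Let $e(x)=e^{ik\cdot x}$ and $c=(1-e)b$. A subscript $+$ on a Fourier transform will mean evaluation at $l+k$ instead of $l$. Define
\[
Y=\hat c^{\,2}\hat G\hat G_+\geq0,\qquad X=\int Y\hat G^2.
\]

\medskip\noindent\textbf{Bounding $X$.}
Since $b$ is even,
\[
\hat c(l)=2\sum_xb(x)\sin\frac{k\cdot x}2\,\sin\frac{(2l+k)\cdot x}2.
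\]
Use $|\sin(\theta+\theta')|\leq|\sin\theta|+|\sin\theta'|$ on the last factor, and then Cauchy--Schwarz. This gives $\hat c(l)^2\leq2E(k)(E(l)+E(l+k))$, so that
\begin{equation}\label{eq:Y}
Y\leq2\kappa E\,(\hat G+\hat G_+).
\end{equation}
It follows from \eqref{eq:Y} and H\"older's inequality that $\int Y\hat g^2\leq4\kappa E(\gamma_2+\gamma_3)$.

We also have $\hat G-\hat G_+=\hat c\,\hat G\hat G_+$. Thus, by Parseval's identity,
\[
\int Y=\int\hat c\,(\hat g-\hat g_+)=2\sum_x(1-\cos k\cdot x)b(x)g(x)\leq2\gamma_\infty E.
\]
Minkowski's inequality for $\hat G=1+\hat g$ in the measure $Y\,dl$ now yields $X\leq\xi E$.

\medskip\noindent\textbf{Bounding $W_0$.}
By Parseval's identity and Cauchy--Schwarz,
\[
2\sum wg^2=\int(\hat G-\hat G_+)^2=\int Y\hat G\hat G_+\leq\Bigl(\int Y\hat G^2\int Y\hat G_+^2\Bigr)^{1/2}=X.
\]
The last equality uses the substitution $l\mapsto-l-k$, which preserves $Y$.

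\medskip\noindent\textbf{Bounding $W$.}
Multiplying $G=\delta+b*G$ by $e$ gives $eG=\delta+(eb)*(eG)$. This implies the resolvent identity $(1-e)G=G*c*(eG)$. Substituting the identity into itself once gives
\[
(1-e)G=G*c*G-G*c*G*c*(eG).
\]
Replace $k$ by $\sigma k$ and average over $\sigma\in\Gamma$. Since $wG=wg$, we obtain
\begin{equation}\label{eq:res}
wg=G*(wb)*G-r,
\end{equation}
where $\hat r$ is the average of the images of $Y\hat G$ under $\Gamma$. In particular $\|r*G\|_\infty\leq X$.

The function $w|b|$ is symmetric, vanishes at $0$, and has sum $E$. Non-zero orbits have at least $14$ elements, so $\|wb\|_\infty\leq E/14$. Therefore
\[
\|(wg)*G\|_\infty\leq\|wb\|_\infty+\|wb\|_1\,\|G*G*G-\delta\|_\infty+X\leq\bigl(\tfrac1{14}+S+\xi\bigr)E.
\]

\medskip\noindent\textbf{Bounding $H$.}
We have $\|wb\|_2\leq14^{-1/2}E$ and $|\widehat{wb}|\leq E$. Writing $\hat G^2=1+2\hat g+\hat g^2$ gives
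\[
\|\widehat{wb}\,\hat G^2\|_{3/2}\leq\bigl(14^{-1/2}+2\gamma_2^{1/2}+\gamma_3^{2/3}\bigr)E.
\]
By H\"older's inequality and \eqref{eq:Y},
\[
\|Y\hat G\|_{3/2}\leq X^{1/2}\|Y\|_3^{1/2}\leq(4\kappa\xi)^{1/2}T'^{1/6}E.
\]
Thus \eqref{eq:res} yields $\|\widehat{wg}\|_{3/2}\leq VE$. Similarly, $\|\hat h\|_{3/2}=\|\hat g+\hat g^2\|_{3/2}\leq\gamma_2^{1/2}+\gamma_3^{2/3}$.

Let $f_1=f_2=|\hat h|$ and $f_3=|\widehat{wg}|$. By Fourier inversion, the sum in the definition of $H$ is at most
\[
\iiint f_1(l_1)f_2(l_2)f_3(l_3)\,\hat G(l_1-l_2)\hat G(l_2-l_3)\hat G(l_3-l_1).
\]
The integrand is the geometric mean of $f_1(l_1)^{3/2}f_2(l_2)^{3/2}\hat G(l_2-l_3)^3$ and its two cyclic permutations. The integral of each of these factorizes. H\"older's inequality therefore bounds the sum by $\|\hat h\|_{3/2}^2\|\widehat{wg}\|_{3/2}\|\hat G\|_3^3$, which gives the claim.
\end{proof}

\section{The pointwise bound}

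In this section we prove the following proposition and deduce the main theorems.

\begin{prop}\label{prop:point}
Let $d\geq3$. If $|D|_*<\infty$ and \eqref{eq:IR} holds, then $\tau_{z_c}(x)\preceq\langle x\rangle^{2-d}$.
\end{prop}

Write $\tau^\eps=\tau_{z_c-\eps}$ and $m(\eps)=|\tau^\eps|_*$. For $\eps>0$, $m(\eps)$ is finite by Lemma~\ref{lem:cont}, and it is non-increasing in $\eps$. The function $\tau_z(x)$ is left-continuous in $z$, being a supremum of continuous increasing functions. Since $D$ has finite variance, $\lambda(k)\preceq|k|^2$. Letting $k\to0$ in the last bound of \eqref{eq:IR} therefore gives
\begin{equation}\label{eq:second}
\sum_x|x|^2\tau^\eps(x)\preceq\eps^{-2}.
\end{equation}

The first lemma bounds the critical two-point function in terms of a subcritical one.

\begin{lemma}[Smoothing]\label{lem:smooth}
For $0<\eps\leq z_c$ and $x\in\Z^d$,
\[
\tau_{z_c}(x)\preceq\eps^{(d-2)/2}+\bigl(m(\eps)+\eps^{-1}\bigr)\langle x\rangle^{-\nu}.
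\]
\end{lemma}

\begin{proof}
For $z_c-\eps\leq z'<z_c$, apply Lemma~\ref{lem:sprinkle} $d$ times to get
\[
\tau_{z'}\leq\sum_{n=0}^{d-1}\eps^n(\tau^\eps*D)^{*n}*\tau^\eps+\eps^d(\tau^\eps*D)^{*d}*\tau_{z'}.
\]
Since $\eps\|\tau^\eps\|_1\preceq1$, \eqref{eq:conv} shows that the sum has $|\cdot|_*$ norm $\preceq m(\eps)+\eps^{-1}$. By Fourier inversion and \eqref{eq:IR}, the last term is
\[
\preceq\eps^d\int(\eps+|k|^2)^{-d}|k|^{-2}\preceq\eps^{(d-2)/2},
\]
uniformly in $x$ and $z'$. Let $z'\uparrow z_c$.
\end{proof}

The second lemma controls the subcritical tail. Its proof uses the numerical constant in the susceptibility bound, through the inequality $2/0.988<13/6$.

\begin{lemma}\label{lem:tail}
We have $m(\eps)\preceq\eps^{-13/6}$ for $0<\eps\leq z_c$.
\end{lemma}

\begin{proof}
Fix $\eps_0>0$ and let $\Theta=\sup_{\eps_0\leq\eps\leq z_c}\eps^{13/6}m(\eps)<\infty$. Below, $C$ denotes constants independent of $\eps_0$. Let $\eps\in[\eps_0,z_c]$ and $x\neq0$, and let $a\geq1$ be a constant to be chosen.

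\medskip\noindent\textbf{Case 1: $\eps|x|^2\geq a^2$.}
Let $s\in[\eps,z_c]$ and $\theta\in(0,1)$. If $y_1+y_2+y_3=x$, then at least one of the following holds:
\begin{enumerate}
\item $\max\{|y_1|,|y_3|\}\geq(1-\theta)|x|$;
\item $|y_2|\geq\theta|x|/2$;
\item $\min\{|y_1|,|y_3|\}\geq\theta|x|/2$.
\end{enumerate}
Split the convolution $\tau^s*D*\tau^s(x)$ accordingly, using \eqref{eq:second} and Markov's inequality in the third case. This gives
\[
|x|^\nu\,\tau^s*D*\tau^s(x)\leq\frac{2m(s)}{(1-\theta)^\nu\,0.988\,s}+\frac{C_\theta}{s^2}+\frac{C_\theta\,m(s)}{s^2|x|^2}.
\]
We have $s|x|^2\geq a^2$ and $2/0.988<2.03$. We can therefore fix $\theta$ small, and then $a$ large, so that the right side is at most $2.1\,m(s)/s+Cs^{-2}$. The integral inequality in Lemma~\ref{lem:cont} gives
\[
|x|^\nu\tau^\eps(x)\leq\int_\eps^\infty\bigl(2.1\,\Theta s^{-19/6}+Cs^{-2}\bigr)\,ds\leq(0.97\,\Theta+C)\,\eps^{-13/6}.
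\]

\medskip\noindent\textbf{Case 2: $\eps|x|^2<a^2$.}
Let $a'\geq a$ be another constant and put $\eps'=(a'/|x|)^2>\eps$. If $\eps'\leq z_c$, apply Lemma~\ref{lem:smooth} at $\eps'$. Since $\nu-d+2=13/3$,
\begin{align*}
|x|^\nu\tau^\eps(x)&\leq C\Bigl(a'^{\,d-2}|x|^{13/3}+(\Theta+1)\eps'^{-13/6}\Bigr)\\
&\leq C\Bigl(a'^{\,d-2}a^{13/3}+(\Theta+1)(a/a')^{13/3}\Bigr)\eps^{-13/6},
\end{align*}
with $C$ independent of $a'$. Fix $a'$ so large that the coefficient of $\Theta\eps^{-13/6}$ is at most $1/2$. If instead $\eps'>z_c$, then $|x|$ is bounded by a constant, and so is $|x|^\nu\tau^\eps(x)$.

\medskip
Together with the trivial bound at $x=0$, the two cases give $\Theta\leq0.97\,\Theta+C$. Hence $\Theta$ is bounded independently of $\eps_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:point}]
Apply Lemmas~\ref{lem:smooth} and~\ref{lem:tail} with $\eps=\langle x\rangle^{-2}\leq z_c$. This gives
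\[
\tau_{z_c}(x)\preceq\langle x\rangle^{2-d}+\langle x\rangle^{13/3-\nu}=2\langle x\rangle^{2-d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Combine Propositions~\ref{prop:RW}, \ref{prop:IR} and~\ref{prop:point}. The bound on the triangle diagram extends to $z_c$ by monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $d>3\alpha$, the conclusions hold by \cite{I}. Otherwise $d\geq7$ and $\alpha\geq d/3\geq7/3$, and by \cite{I} it suffices to prove \eqref{eq:twopoint}. Define
\[
p(x)=\mathbf 1(x\neq0)\bigl(1-e^{-\beta_cJ(\|x\|)}\bigr),\qquad z_*=\sum_xp(x),\qquad D=p/z_*.
\]
Then $D$ is a step distribution, it is a non-increasing function of $\|x\|$ off the origin, and $D(x)\preceq\langle x\rangle^{-d-7/3}$. The susceptibility is infinite at $\beta_c$ \cite{AN}, so $z_*\geq1$ and $\|D\|_\infty\leq\|p\|_\infty$. Thus each hypothesis of Theorem~\ref{thm:main} implies the corresponding hypothesis of Theorem~\ref{thm:D}.

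For $t<1$, concavity gives $tp(x)\leq1-e^{-t\beta_cJ(\|x\|)}$. By sharpness of the phase transition \cite{AB}, it follows that $\chi(tz_*)<\infty$, and hence that $z_*\leq z_c$. Theorem~\ref{thm:D} now yields
\[
\P_{\beta_c}(0\leftrightarrow x)=\tau_{z_*}(x)\leq\tau_{z_c}(x)\preceq\langle x\rangle^{2-d},
\]
which is \eqref{eq:twopoint}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} M. Aizenman and D. J. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108, 1987.
\bibitem{AN} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36, 1984.
\bibitem{Ball} K. Ball. Cube slicing in $\R^n$. \emph{Proc. Amer. Math. Soc.} 97, 1986.
\bibitem{BA} D. J. Barsky and M. Aizenman. Percolation critical exponents under the triangle condition. \emph{Ann. Probab.} 19, 1991.
\bibitem{BR} A. Blanc-Renaudie. Markovian renormalisation for percolation in high-dimension: Semi-decidability of mean field behavior. arXiv:2609.20764, 2026.
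\bibitem{BCHSS} C. Borgs, J. T. Chayes, R. van der Hofstad, G. Slade and J. Spencer. Random subgraphs of finite graphs II: The lace expansion and the triangle condition. \emph{Ann. Probab.} 33, 2005.
\bibitem{CS} L.-C. Chen and A. Sakai. Critical two-point functions for long-range statistical-mechanical models in high dimensions. \emph{Ann. Probab.} 43, 2015.
\bibitem{DMPS} H. Duminil-Copin, A. Markar, R. Panis and G. Slade. A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438, 2026.
\bibitem{DP} H. Duminil-Copin and R. Panis. An alternative approach for the mean-field behaviour of spread-out Bernoulli percolation in dimensions $d>6$. arXiv:2410.03647, 2024.
\bibitem{FH} R. Fitzner and R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.} 22, 2017.
\bibitem{HKS} S. Handa, Y. Kamijima and A. Sakai. A survey on the lace expansion for the nearest-neighbor models on the BCC lattice. \emph{Taiwanese J. Math.} 24, 2020.
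\bibitem{Hara} T. Hara. Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. \emph{Ann. Probab.} 36, 2008.
\bibitem{HHS03} T. Hara, R. van der Hofstad and G. Slade. Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models. \emph{Ann. Probab.} 31, 2003.
\bibitem{HS} T. Hara and G. Slade. Mean-field critical behaviour for percolation in high dimensions. \emph{Comm. Math. Phys.} 128, 1990.
\bibitem{HHS08} M. Heydenreich, R. van der Hofstad and A. Sakai. Mean-field behavior for long- and finite range Ising model, percolation and self-avoiding walk. \emph{J. Stat. Phys.} 132, 2008.
\bibitem{Hyp} T. Hutchcroft. Percolation on hyperbolic graphs. \emph{Geom. Funct. Anal.} 29, 2019.
\bibitem{I} T. Hutchcroft. Critical long-range percolation I: High effective dimension. arXiv:2508.18807, 2025.
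\bibitem{III} T. Hutchcroft. Critical long-range percolation III: The upper critical dimension. arXiv:2508.18809, 2025.
\bibitem{Slade} G. Slade. \emph{The Lace Expansion and its Applications}. Lecture Notes in Mathematics 1879, Springer, 2006.
\end{thebibliography}

\end{document}
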